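\documentclass[12pt]{article}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\lf}{\mathfrak l}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\bt}{\mathbf t}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title{Root systems of simple Lie algebras\\ in characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent ABSTRACT. The root systems of finite-dimensional simple Lie algebras over an algebraically closed field of characteristic 2, taken with respect to tori of maximal dimension, are determined. It is proved that a simple Lie algebra of absolute toral rank $r$ is classical, or lies in one of three series of Kaplansky, or has toral stabilizer $GL_r(\F_2)$ with $r\geqslant 3$. In the last case all $2^r-1$ nonzero characters are roots of the same multiplicity. In particular, outside the two explicit lists the eigenvalues of every inner derivation form an additive group. It follows that there are no simple Lie algebras of dimension 4, 5, 6, 9, 11, 12 or 13.

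\bigskip\bigskip

Over an algebraically closed field of characteristic $p>3$ a finite-dimensional simple Lie algebra is classical, of Cartan type, or a Melikyan algebra (see \cite{PS}, \cite{St}). In characteristic 2 there are many more examples and no classification. I.~Kaplansky \cite{Kap} constructed several series from bilinear and quadratic forms over $\F_2$. L.~Lin \cite{Lin} included one of them in a family of Hamiltonian algebras with a symmetric Poisson bracket. A.V.~Kondrateva, M.I.~Kuznetsov and N.G.~Chebochko \cite{KKC} extended this family to a theory of non-alternating Hamiltonian Lie algebras and showed that these behave as algebras of Cartan type. Further examples are surveyed in \cite{BGLLS}. It is natural to ask what all these algebras have in common, and whether the division into classical algebras and algebras resembling those of Cartan type survives in characteristic 2.

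The known general results concern small rank. S.M.~Skryabin \cite{Sk} proved that there are no simple Lie algebras of absolute toral rank 1. A classification in absolute toral rank 2 was announced by A.~Grishkov and A.~Premet (see \cite{PS}, \cite{GZ}), and the case of a Cartan subalgebra of toral rank 1 was settled by A.~Grishkov and P.~Zusmanovich \cite{GZ}. Small dimensions over $\F_2$ were investigated by computer in \cite{VL}, \cite{Ei}. In another direction, R.~Farnsteiner \cite{Fa} attached to a restricted Lie algebra a subgroup of $GL_r(\F_p)$, the toral stabilizer, which generalizes the Weyl group. J.-M.~Bois, R.~Farnsteiner and B.~Shu \cite{BFS} showed that for $p\geqslant 3$ it is the whole of $GL_r(\F_p)$ for the restricted algebras of Cartan type.

In this paper we obtain the division in characteristic 2 for every rank. We prove that a simple Lie algebra $L$ of absolute toral rank $r$ is classical, or is one of Kaplansky's algebras associated with a symplectic space over $\F_2$, or has toral stabilizer $GL_r(\F_2)$ with $r\geqslant 3$ (Theorem 5.3). Thus the toral stabilizer is always transitive on the roots, and every simple algebra in which some nonzero character fails to be a root is on an explicit list. The result has a consequence that does not mention tori. If the eigenvalues of a single inner derivation of $L$ are not closed under addition, or if two of its nonzero eigenvalues have different multiplicities, then $L$ is classical or a Kaplansky algebra (Corollary 5.1). Every other simple algebra has dimension at least $2^r-1$. This leaves only the dimensions 3, 7, 8 and 10 below 14 (Corollary 5.2). We also show that the three-dimensional simple algebra is a subquotient of every non-solvable Lie algebra (Corollary 5.3). The algebras with toral stabilizer $GL_r(\F_2)$ are not classified here. The example at the end of the paper shows that non-alternating Hamiltonian algebras occur among them.

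We use the toral switching of D.J.~Winter \cite{Wi} and A.~Premet \cite{Pr} to produce transvections in the toral stabilizer (Section 1). The main step is to show that for a simple algebra these transvections generate an irreducible group (Section 2). By a theorem of J.~McLaughlin \cite{McL} this group is $GL_r(\F_2)$ or preserves a symplectic form, and in the second case we reconstruct the algebra (Sections 3--5). The reconstruction needs the structure of algebras of absolute toral rank 2. Since the announced classification does not appear to be in print, Section 4 proves what is needed; the answer in that rank is due to Grishkov and Premet, and Proposition 4.1 also follows from \cite[Theorem 5.1]{GZ}. For the relation between Kaplansky's algebras and geometries over $\F_2$ see \cite{Cu}.

Throughout, $K$ is an algebraically closed field of characteristic 2, and all algebras are finite-dimensional over $K$.

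\setcounter{section}{-1}
\section{Tori and root spaces}

In a restricted Lie algebra we write $x^2$ for $x^{[2]}$, so that
$$(x+y)^2=x^2+y^2+[x,y],\qquad [x^2,y]=[x,[x,y]].$$
The semisimple part of $x$ is denoted by $x_s$. An element is \textit{toral} if $x^2=x$, and \textit{nilpotent} if $x_s=0$. A restricted subalgebra is \textit{nil} if all its elements are nilpotent. Let $\MT(\mathfrak a)$ be the maximal dimension of a torus of $\mathfrak a$, and let $T\subseteq\mathfrak a$ be a torus of this dimension. We use the following standard facts (see \cite[Chapter 1]{St}, \cite[Proposition 2.3]{BFS}).
\begin{itemize}
\item[(T1)] If $I$ is a restricted ideal, then $T\cap I$ and $(T+I)/I$ are tori of maximal dimension in $I$ and in $\mathfrak a/I$. In particular, $I$ is nil if and only if $T\cap I=0$.
\item[(T2)] If $I,I'$ are restricted ideals, then $(I+I')\cap T=I\cap T+I'\cap T$. This follows from (T1) by counting dimensions.
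\item[(T3)] The centralizer of $T$ is nilpotent. The semisimple elements of a nilpotent restricted algebra form a central torus, which is killed by all derivations. Hence, if $\n$ is a nilpotent restricted subalgebra normalized by $T$, then $x_s\in\n\cap T$ for all $x\in\n$.
\end{itemize}

From now on $L$ is a simple Lie algebra and $\g\subseteq\Der L$ is the restricted subalgebra generated by $L$. The number $r=\MT(\g)$ is the \textit{absolute toral rank} of $L$.

\begin{theorem}[{\cite[Theorem 6.5]{Sk}}]
Every simple Lie algebra over $K$ has absolute toral rank at least $2$. Hence a restricted Lie algebra $\mathfrak a$ with $\MT(\mathfrak a)\leqslant1$ is solvable.
\end{theorem}

A \textit{frame} is an $r$-tuple $\bt=(t_1,\ldots,t_r)$ of commuting, linearly independent toral elements of $\g$. It spans a torus $T$, and it identifies the group of characters of $T$ with $\Gamma=\F_2^r$ and the group of toral elements of $T$ with $\Gamma^*$. We have the root decompositions
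$$\g=H\oplus\bigoplus_{\alpha\neq0}L_\alpha,\qquad L=L_0\oplus\bigoplus_{\alpha\ne0}L_\alpha ,$$
where $H$ is the centralizer of $T$ and $L_0=L\cap H$. A \textit{root} is a nonzero $\alpha\in\Gamma$ with $L_\alpha\neq0$. The roots span $\Gamma$, because $T$ acts faithfully on $L$. If $x_s\in T$ and $\delta\in\Gamma$, we write $\delta(x)$ for $\delta(x_s)$. For a subgroup $A\subseteq\Gamma$ put $\g(A)=H+\sum_{\alpha\in A}L_\alpha$. The common kernel $A^\perp\subseteq T$ of the elements of $A$ is central in $\g(A)$. For $A=\{0,\alpha\}$ we write $\g(\alpha)$ and $\alpha^\perp$.

The frames form a smooth variety, and $GL(\Gamma)$ acts on it and permutes its irreducible components transitively (\cite{Fa}, see \cite[Section 1]{BFS}). Fix a component $\X$. Its stabilizer $W\subseteq GL(\Gamma)$ is the \textit{toral stabilizer} of $L$. Every torus of dimension $r$ is spanned by a frame from $\X$. The number $\dim L_\alpha$ is the rank of an idempotent depending regularly on the frame, so it is constant on $\X$. Consequently
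\begin{equation}\label{mult}
\dim L_{w\alpha}=\dim L_\alpha\qquad(w\in W).
\end{equation}
Unless stated otherwise, frames belong to $\X$.

\begin{lemma}\label{gen}
Let $A$ be a proper subgroup of $\Gamma$. Then $L_\gamma=\sum_{\alpha\notin A}[L_\alpha,L_{\alpha+\gamma}]$ for every $\gamma\in A$. In particular, the spaces $L_\alpha$, $\alpha\notin A$, generate $L$.
\end{lemma}
\begin{proof}
For $M=\sum_{\alpha\notin A}L_\alpha$ the space $M+[M,M]$ is a nonzero ideal of $L$.
\end{proof}

\begin{lemma}\label{ideal}
Let subspaces $R_\alpha\subseteq L_\alpha$, $\alpha\ne0$, satisfy $[L_\beta,R_\alpha]\subseteq R_{\alpha+\beta}$ for all distinct nonzero $\alpha,\beta$. Then either $R_\alpha=0$ for all $\alpha$, or $R_\alpha=L_\alpha$ for all $\alpha$.
\end{lemma}
\begin{proof}
Since $r\geqslant2$, Lemma \ref{gen} applies to $A=\{0,\alpha\}$. It shows that $L_0$ is spanned by the $[L_\beta,L_\beta]$ with $\beta\neq0,\alpha$, whence $[L_0,R_\alpha]\subseteq R_\alpha$. By the Jacobi identity $[R_\alpha,L_\alpha]$ maps $L_\beta$ into $R_\beta$ for $\beta\ne0,\alpha$. Therefore it maps $L_\alpha=\sum[L_\beta,L_{\alpha+\beta}]$ into $R_\alpha$. So $\sum R_\alpha+\sum[R_\alpha,L_\alpha]$ is an ideal of $L$.
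\end{proof}

We now describe the algebras occurring in the answer. The \textit{classical} algebras are the simple quotients of the Chevalley algebras of types $A_n$ $(n\geqslant2)$, $D_n$ $(n\geqslant4)$, $E_6$, $E_7$, $E_8$. Their dimensions are $8,14,24,26,\ldots$\,. If a simple Lie algebra is a $G$-stable ideal of $\Lie G$ for a simple algebraic group $G$ over $K$, then it is classical (\cite{Ho}, \cite{Hi}).

Let $(\ ,\ )$ be a nondegenerate alternating form on $\Gamma$, and let $\Delta\subset\Gamma$ be one of the following sets:
\begin{itemize}
\item[(K1)] all nonzero vectors;
\item[(K2)] the nonsingular vectors of a quadratic form with polar form $(\ ,\ )$, where the hyperbolic forms in dimensions 2 and 4 are excluded;
\item[(K3)] the images of the vectors of weight 2, where $\Gamma$ is the even weight subspace of $\F_2^n$ modulo its radical, $n\geqslant5$.
\end{itemize}
The \textit{Kaplansky algebra} $\mathcal K(\Delta)$ has a basis $e_\alpha$, $\alpha\in\Delta$, with $[e_\alpha,e_\beta]=(\alpha,\beta)e_{\alpha+\beta}$. In case (K3) it is the algebra of alternating $n\times n$ matrices. For $r=2$ it is the three-dimensional simple algebra, denoted by $\mathfrak s$. The dimensions of these algebras are $3,10,15,21,\ldots$\,.

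\begin{theorem}[\cite{McL}]\label{mcl}
Let $G$ be an irreducible subgroup of $GL(\Gamma)$ generated by transvections, $r\geqslant 2$. Then either $r\geqslant3$ and $G=GL(\Gamma)$, or $G$ preserves a nondegenerate alternating form and its transvections are the maps $\gamma\mapsto\gamma+(\gamma,\alpha)\alpha$, $\alpha\in\Delta$, with $\Delta$ as in {\rm(K1)--(K3)}. In both cases all transvections of $G$ are conjugate in $G$.
\end{theorem}

\section{Transvections in the toral stabilizer}

For $\alpha\neq0$ let $\n(\alpha)$ be the restricted subalgebra generated by $L_\alpha$. It is an ideal of $\g(\alpha)$, and $\n(\alpha)=L_\alpha\oplus H_\alpha$, where $H_\alpha$ is the restricted subalgebra generated by the squares $x^2$, $x\in L_\alpha$. The space $H_\alpha$ is an ideal of $H$ containing $[L_\alpha,L_\alpha]$. Put $T_\alpha=T\cap H_\alpha$. By Lemma \ref{gen} the restricted subalgebra $\sum\n(\alpha)$ contains $L$. Together with (T2) this gives
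\begin{equation}\label{sum}
H=\sum_{\alpha\ne0}H_\alpha,\qquad T=\sum_{\alpha\neq0}T_\alpha .
\end{equation}
For distinct nonzero $\alpha,\beta$ let $\n(\alpha,\beta)$ be the restricted subalgebra generated by $L_\alpha+L_\beta$. It is an ideal of $\g(\langle\alpha,\beta\rangle)$.

Let $\n$ be a nilpotent restricted subalgebra normalized by $T$, and let $T'$ be a subtorus of $\n\cap T$. Choose a $T$-stable restricted ideal $J$ of $\n$ which is maximal subject to $J\cap T=T'$. We call the $\Gamma$-graded algebra $\n/J$ the \textit{reduction} of $\n$ by $T'$. It has two properties:
\begin{itemize}
\item[(R1)] the image of $x\in\n$ is nilpotent if and only if $x_s\in T'$;
\item[(R2)] a nonzero homogeneous central element of $\n/J$ is not nilpotent.
\end{itemize}
The second one holds because such a nilpotent element would generate a graded nil ideal.

\begin{lemma}\label{one}
Let $\mathfrak a$ be a restricted Lie algebra with $\MT(\mathfrak a)=1$, and let $t\in\mathfrak a$ be toral. Then $[t,\mathfrak a]$ lies in a nil ideal of $\mathfrak a$.
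\end{lemma}
\begin{proof}
We may assume that $\mathfrak a$ has no nonzero nil ideals. By Theorem 0.1 it has a nonzero abelian restricted ideal. This ideal contains a nonzero torus, which is central in $\mathfrak a$ because $[u^2,a]=[u,[u,a]]=0$ for $u$ in the ideal. Since $\MT(\mathfrak a)=1$, this torus contains $t$.
\end{proof}

\begin{lemma}\label{nil}
{\rm(1)} The algebra $\n(\alpha)$ is nilpotent and $T_\alpha\subseteq\alpha^\perp$.

{\rm(2)} The torus $T_\alpha$ is generated by the elements $x_s$, $x\in L_\alpha$.

{\rm(3)} If $\alpha\ne\beta$ and $\alpha(T_\beta)=\beta(T_\alpha)=0$, then $\n(\alpha,\beta)$ is nilpotent and $\alpha,\beta$ vanish on it.
\end{lemma}
\begin{proof}
(1) Apply Lemma \ref{one} to $\g(\alpha)/\alpha^\perp$.

(2) Let $T'$ be the torus generated by the $x_s$, and let $\bar\n$ be the reduction of $\n(\alpha)$ by $T'$. Call its elements of weight $\alpha$ odd, and those of weight 0 even. The odd elements are nilpotent and generate $\bar\n$. By (R2) the centre $Z$ of $\bar\n$ is even and is a torus. Suppose that $\bar\n\neq0$. Then $\bar\n\neq Z$, so there is a homogeneous $x\notin Z$ with $[x,\bar\n]\subseteq Z$. If $x$ is even, it commutes with the odd elements and is central, a contradiction. So $x$ is odd. Then $x^2$ is central and nilpotent, so $x^2=0$. For odd $y$ the element $(x+y)^2=y^2+[x,y]$ is nilpotent, while $[x,y]$ is central and semisimple. Hence $[x,y]=0$, and again $x$ is central. Thus $\bar\n=0$ and $T_\alpha=T'$.

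(3) Put $\gamma=\alpha+\beta$ and $A=\langle\alpha,\beta\rangle$. The character $\gamma$ vanishes on $T_\alpha$, $T_\beta$ and $T_\gamma$. Therefore the restricted ideal $I=\gamma^\perp+\n(\alpha)+\n(\beta)+\n(\gamma)$ of $\g(A)$ meets $T$ in $\gamma^\perp$, and $\MT(I/A^\perp)=1$. For a toral $t\in\gamma^\perp$ with $\alpha(t)=1$ we have $[t,I]=L_\alpha+L_\beta$. By Lemma \ref{one}, $\n(\alpha,\beta)$ is nil modulo $A^\perp$.
\end{proof}

\begin{lemma}\label{quot}
Suppose that $\alpha(T_\beta)\neq0$ and $\beta(T_\alpha)\neq0$. Then the Lie subalgebra $\mathfrak p$ generated by $L_\alpha+L_\beta+L_{\alpha+\beta}$ has a simple quotient $S$ of absolute toral rank $2$. The map $\mathfrak p\to S$ extends to a restricted homomorphism $\pi$ of $\n(\alpha)+\n(\beta)+\n(\alpha+\beta)$ onto the restricted subalgebra of $\Der S$ generated by $S$.
\end{lemma}
\begin{proof}
By Lemma \ref{nil}(2) some $x\in L_\alpha$ acts invertibly on $L_\beta+L_{\alpha+\beta}$, and some $y\in L_\beta$ acts invertibly on $L_\alpha+L_{\alpha+\beta}$. So $\mathfrak p$ is perfect and has a simple quotient $S$. The restricted closure $\n(\alpha)+\n(\beta)+\n(\alpha+\beta)$ of $\mathfrak p$ preserves all ideals of $\mathfrak p$, which gives $\pi$. Its intersection with $\langle\alpha,\beta\rangle^\perp$ is central and lies in $\ker\pi$. Hence $S$ has absolute toral rank at most 2, and equality holds by Theorem 0.1.
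\end{proof}

For $\phi\in\Gamma^*$ with $\phi(\alpha)=0$ let $\tau_{\alpha,\phi}$ be the map $\gamma\mapsto\gamma+\phi(\gamma)\alpha$. We write $\alpha_i=\alpha(t_i)$.

\begin{proposition}\label{switch}
{\rm(1)} Let $x\in L_\alpha$, and let $\mathfrak c$ be the restricted subalgebra generated by $x^2$. The equation $u^2+u=x^2$ has a solution $u\in\mathfrak c$. For every such $u$ the elements $t_i+\alpha_i(x+u)$ form a frame belonging to $\X$.

{\rm(2)} If $\phi$ is a toral element of $T_\alpha$, then $\tau_{\alpha,\phi}\in W$.
\end{proposition}
\begin{proof}
We may assume that $x\neq0$. The algebra $\mathfrak c$ is abelian and commutes with $T$ and with $x$. The map $u\mapsto u^2+u$ is an endomorphism of the connected algebraic group $\mathfrak c$ with finite kernel, so it is surjective. Consider the one-dimensional algebraic group
$$C=\{(s,u)\in K\times\mathfrak c\mid u^2+u=s^2x^2\}.$$
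For $(s,u)\in C$ the elements $t_i+\alpha_i(sx+u)$ are toral and commute. A nontrivial sum of them has the form $t+\alpha(t)(sx+u)$ with $t\neq0$ toral. It is nonzero, since it equals $t$ or acts as the identity on $x$. So these elements form a frame, and we obtain a morphism from $C$ to the variety of frames with $(0,0)\mapsto\bt$.

We claim that $C$ is connected. Its identity component $C^0$ projects onto $K$. If $C^0\neq C$, the elements $u$ with $(0,u)\in C^0$ form a proper subgroup of the group of toral elements of $\mathfrak c$. Choose a nonzero linear form $\delta$ on $\mathfrak c$ with $\delta(u^2)=\delta(u)^2$ which vanishes on this subgroup. Then $\delta(x^2)\neq0$, so the curve $v^2+v=\delta(x^2)s^2$ is irreducible. The image of $C^0$ under $(s,u)\mapsto(s,\delta(u))$ is a closed one-dimensional subgroup of this curve, hence all of it. It therefore contains $(0,1)$, contrary to the choice of $\delta$.

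Thus all the frames above lie in $\X$, which proves (1). Taking $s=0$, we see that $\tau_{\alpha,\phi}\in W$ for every toral $\phi\in\mathfrak c$. By Lemma \ref{nil}(2) such elements $\phi$, for varying $x$, generate the group of toral elements of $T_\alpha$. This proves (2).
\end{proof}

Let $F_\alpha\subseteq\Gamma^*$ be the subgroup generated by the toral elements of the tori $T_\alpha$ for \textit{all} frames in $\X$. Let $W_0$ be the group generated by the $\tau_{\alpha,\phi}$ with $\phi\in F_\alpha$. By Proposition \ref{switch}, $W_0\subseteq W$.

\section{The irreducibility of the toral stabilizer}

\begin{lemma}\label{key}
Let $\alpha,\beta$ be distinct nonzero characters with $\alpha(T_\beta)=\beta(T_\alpha)=0$. Suppose that $\delta\in\Gamma$ vanishes on $F_\alpha$ and on $[L_\alpha,L_\alpha]+[L_\beta,L_\beta]$. Then $\delta$ vanishes on $[L_\alpha,L_\beta]$. If also $\delta(T_\beta)=0$, then $\delta$ vanishes on $\n(\alpha,\beta)$.
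\end{lemma}
\begin{proof}
Put $\gamma=\alpha+\beta$. By Lemma \ref{nil}(3) the algebra $\n=\n(\alpha,\beta)$ is nilpotent. Let $\n/J$ be its reduction by $\n\cap\delta^\perp$, and let $\lf$ be the Lie subalgebra of $\n/J$ generated by the images of $L_\alpha$ and $L_\beta$. Its components $\lf_\alpha$, $\lf_\beta$, $\lf_\gamma$, $\lf_0$ are the images of
$$L_\alpha,\quad L_\beta,\quad [L_\alpha,L_\beta],\quad [L_\alpha,L_\alpha]+[L_\beta,L_\beta].$$
The elements of $\lf_0$ and of $\lf_\alpha$ are nilpotent by (R1). By (R2) these two components contain no nonzero central elements. Since $\lf$ is nilpotent, no nonzero graded ideal of $\lf$ lies in $\lf_0+\lf_\alpha$. We shall prove that $\lf_\gamma=0$. Suppose the contrary.

\underline{Step 1.} Let $\lf^i$ be the lower central series of $\lf$. Choose $\epsilon\in\{\beta,\gamma\}$, $x\in\lf^i_\alpha$ and $y\in\lf^j_\epsilon$ such that $z=[x,y]\ne0$ and $k=i+j$ is as large as possible. We show that $z$ is central.

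By the choice of $k$ the space $\lf^k_\alpha$ commutes with $\lf_\beta+\lf_\gamma$. Hence $\lf^k_\alpha+[\lf^k_\alpha,\lf_\alpha]$ is a graded ideal, and so $\lf^k_\alpha=0$. It follows that $[z,\lf_\epsilon]=0$. Also $[z,\lf_\alpha]=0$ by the choice of $k$. If $\epsilon=\beta$, this shows that $z$ is central.

Let $\epsilon=\gamma$. For $y'\in\lf_\beta$ consider
$$w=[z,y']=[x,[y,y']]+[[x,y'],y]\in\lf_0^{k+1}.$$
We have $[w,\lf_\alpha]\subseteq\lf^k_\alpha=0$. For $y''\in\lf_\beta$ the Jacobi identity expresses $[w,y'']$ as a sum of elements of spaces $[\lf^{i'}_\alpha,\lf_\gamma^{j'}]$ with $i'+j'=k+2$, and these spaces are zero. So $w$ is central of weight 0, whence $w=0$. Thus $z$ is central in this case too.

\underline{Step 2.} Lift $y$ to $\tilde y\in\n\cap L_\epsilon$, and let $t_i'=t_i+\epsilon_i(\tilde y+u)$ be a frame given by Proposition \ref{switch}(1). It normalizes $\n$ and $J$. The operator $\ad u$ is a polynomial in $(\ad\tilde y)^2$ without constant term, so it kills $x$ and $z$. Therefore
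$$[t_i',x+z]=\alpha_ix+(\alpha_i+\epsilon_i)z+\epsilon_iz=\alpha_i(x+z).$$
Hence $x+z$ is the image of an element $x'\in\n$ which has weight $\alpha$ for the new frame. Since $x$ is nilpotent and $z$ is central and not nilpotent, $x+z$ is not nilpotent. By (R1), $\delta(x'_s)\neq0$. Now $x'_s\in\n\cap T\subseteq\epsilon^\perp$, so $x'_s$ has the same coordinates in both frames. Thus $\delta$ does not vanish on the torus $T_\alpha$ of the new frame. This contradicts the assumption on $F_\alpha$.

So $\lf_\gamma=0$, which gives the first assertion. If $\delta(T_\beta)=0$, the elements of $\lf_\beta$ are nilpotent as well. Then $\lf$ has zero centre by (R2), so $\lf=0$ and $\n=J$.
\end{proof}

\begin{theorem}\label{irr}
The group $W_0$ acts irreducibly on $\Gamma$.
\end{theorem}
\begin{proof}
Let $A$ be a proper $W_0$-stable subgroup of $\Gamma$, and let $\delta\in A$. If $\alpha\notin A$, then every element of $A$ vanishes on $F_\alpha$, and hence on $T_\alpha$.

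Let $0\ne\gamma\in A$. For $\alpha\notin A$ put $\beta=\alpha+\gamma$. Then $\beta\notin A$ and $\alpha(T_\beta)=\beta(T_\alpha)=0$. By (T2), $\delta$ vanishes on $H_\alpha+H_\beta$. So by Lemma \ref{key} the restricted ideal $\n(\alpha,\beta)\cap\g(\gamma)$ of $\g(\gamma)$ meets $T$ inside $\delta^\perp$. The sum of these ideals over all $\alpha\notin A$ contains $L_\gamma$ by Lemma \ref{gen}, and therefore contains $\n(\gamma)$. By (T2), $\delta(T_\gamma)=0$.

Thus $\delta$ vanishes on all the tori $T_\alpha$, and $\delta=0$ by \eqref{sum}.
\end{proof}

\section{The bilinear form on the root spaces}

By Theorems \ref{irr} and \ref{mcl}, either $r\geqslant3$ and $W_0=GL(\Gamma)$, or $W_0$ preserves a nondegenerate alternating form $(\ ,\ )$. From here until Theorem 5.3 we assume the second alternative. Let $\Delta$ be the set from Theorem \ref{mcl}.

Let $h_\alpha\in T$ be the toral element defined by $\beta(h_\alpha)=(\beta,\alpha)$. Then $h_{\alpha+\beta}=h_\alpha+h_\beta$, and $h_\alpha,h_\beta$ are linearly independent for distinct nonzero $\alpha,\beta$. For every frame in $\X$ we have
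\begin{equation}\label{rigid}
T_\alpha\subseteq Kh_\alpha .
\end{equation}
Call $\alpha$ \textit{real} (for the given frame) if $T_\alpha\neq0$. Real roots belong to $\Delta$, and they span $\Gamma$ by \eqref{sum}. Since $W_0$ is transitive on $\Delta$, formula \eqref{mult} shows that
\begin{equation}\label{delta}
\text{if all roots are real, then the set of roots is }\Delta .
\end{equation}
For $x\in L_\alpha$ define $q(x)\in K$ by $(x^2)_s=q(x)h_\alpha$. By Lemma \ref{nil}(2), $\alpha$ is real if and only if $q$ is nonzero on $L_\alpha$. Let $N$ be the largest nil ideal of $H$.

\begin{lemma}
We have $[H,L_0]\subseteq N$ and $L_0\subseteq T\oplus N$.
\end{lemma}
\begin{proof}
For $\alpha\neq\beta$ the ideal $H_\alpha\cap H_\beta$ of $H$ is nil by \eqref{rigid}, so $[H_\alpha,H_\beta]\subseteq N$. By Lemma \ref{gen}, $L_0\subseteq\sum_{\beta\neq\alpha}H_\beta$ for each $\alpha$. Hence $[H_\alpha,L_0]\subseteq N$, and the first inclusion follows from \eqref{sum}. The centre of $H/N$ contains no nonzero nilpotent elements, so it is the image of $T$. This gives the second inclusion.
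\end{proof}

In particular, the map $k\mapsto k_s$ is linear on $L_0$. So the formula
$$[x,x']_s=b(x,x')h_\alpha\qquad(x,x'\in L_\alpha)$$
defines an alternating bilinear form $b$ on each root space.

\begin{proposition}\label{form}
Let $\alpha,\beta$ be distinct and nonzero. For $x,x'\in L_\alpha$, $y\in L_\beta$, $z\in L_{\alpha+\beta}$ and $k\in H$ we have
\begin{equation}\label{inv}
b([x,y],z)=b(x,[y,z]),\qquad b([k,x],x')=b(x,[k,x']).
\end{equation}
Either $b$ is zero on all root spaces, or it is nondegenerate on all of them.
\end{proposition}
\begin{proof}
Taking semisimple parts in the Jacobi identity, we get
$$b([x,y],z)(h_\alpha+h_\beta)+b(x,[y,z])h_\alpha+b(y,[z,x])h_\beta=0,$$
which gives the first equality. The second one holds because $[k,[x,x']]\in N$. The last assertion is Lemma \ref{ideal} applied to the radicals of $b$.
\end{proof}

We call the frame \textit{degenerate} in the first case and \textit{nondegenerate} in the second. For a degenerate frame $[H,H]\subseteq L_0\subseteq N$, so $H=T\oplus N$. Then $q$ is the square of a linear form on each root space, and we put
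$$R_\alpha=\{x\in L_\alpha\mid q(x)=0\}.$$

\section{Sections of rank two}

In Propositions \ref{deg2} and \ref{nondeg2} we assume that $r=2$. Since $GL_2(\F_2)$ preserves the alternating form, Section 3 applies to every frame of $\g$. The nonzero characters, in any order, are denoted by $\alpha,\beta,\gamma$. By Lemma \ref{gen} we have $L_\alpha=[L_\beta,L_\gamma]$, so all three are roots.

\begin{proposition}\label{deg2}
If $r=2$ and the frame is degenerate, then $H=T$ and $\dim L=3$.
\end{proposition}
\begin{proof}
For $x\in L_\alpha$ write $x^2=q(x)h_\alpha+\nu(x)$ with $\nu(x)\in N$. By \eqref{sum} the elements $\nu(x)$, taken for the three roots, generate $N$ as a restricted algebra. Let $y\in L_\beta$ and $z\in L_\gamma$, and put $x=[y,z]$, $n=\nu(y)+\nu(z)$, $c=q(y)+q(z)$. Then
$$k=(y+z)^2=q(y)h_\beta+q(z)h_\gamma+n+x,$$
and a direct computation gives
\begin{equation}\label{kk}
k^2+ck\equiv\bigl(q(y)q(z)+q(x)\bigr)h_\alpha+[n,x]\pmod N .
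\end{equation}
The semisimple part of $k^2+ck$ commutes with $y+z$, while $\ad h_\alpha$ is the identity on $L_\beta+L_\gamma$. Therefore
\begin{equation}\label{obs}
\text{if }(k^2+ck)_s\in Kh_\alpha,\text{ then }(k^2+ck)_s=0 .
\end{equation}

\underline{Step 1.} Let $U_\alpha$ be the largest $N$-submodule of $R_\alpha$. Then $N+U_\alpha$ is a restricted ideal of $H+U_\alpha$. It is nil by (T1), and it commutes with $h_\alpha$. So \eqref{kk} and \eqref{obs} show that
\begin{equation}\label{iso}
[y,z]\in U_\alpha\quad\text{implies}\quad q(y)q(z)=0 .
\end{equation}
At least two roots are real, say $\beta$ and $\gamma$. By \eqref{iso}, $U_\alpha\neq L_\alpha$, so $\alpha$ is real too.

\underline{Step 2.} We show that $U_\alpha=0$. If $y\in L_\beta$ and $q(y)\neq0$, then $Y=\ad y$ maps $L_\gamma$ bijectively onto $L_\alpha$, and $Y^{-1}U_\alpha\subseteq R_\gamma$ by \eqref{iso}. Let $V\subseteq R_\gamma$ be the sum of the spaces $Y^{-1}U_\alpha$ over all such $y$. For $x\in U_\alpha$ and $n\in N$ we have
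$$[n,Y^{-1}x]=Y^{-1}[n,x]+Y^{-1}[[n,y],Y^{-1}x].$$
The last term is the derivative at $s=0$ of the rational curve $(\ad(y+s[n,y]))^{-1}x$, which lies in $V$. So $V$ is an $N$-submodule and $V\subseteq U_\gamma$.

By symmetry $U_\alpha,U_\beta,U_\gamma$ have the same dimension, whence $YU_\gamma=U_\alpha$. The vectors $y$ with $q(y)\ne0$ span $L_\beta$, so $[L_\beta,U_\gamma]\subseteq U_\alpha$, and this holds for every ordering of the roots. Since $U_\alpha\ne L_\alpha$, Lemma \ref{ideal} gives $U_\alpha=U_\beta=U_\gamma=0$.

\underline{Step 3.} By Step 2 and Engel's theorem the centralizer of $N$ in $L_\alpha$ is spanned by one vector $x_0$, and we may assume that $q(x_0)=1$. Define $y_0\in L_\beta$ and $z_0\in L_\gamma$ in the same way. Suppose that $\dim L_\alpha>1$. Then there are a nonzero $x_1\in R_\alpha$ and a linear form $\varphi$ on $N$ such that $[n,x_1]=\varphi(n)x_0$ for all $n\in N$.

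Take $y\in L_\beta$ with $q(y)\neq0$, and $z\in L_\gamma$ with $[y,z]=x_1$. Apply \eqref{kk} to the pair $y,sz$, where $s\in K$. The vector $x_0$ commutes with $N$ and has semisimple part $h_\alpha$. So \eqref{obs} gives
$$s^2q(y)q(z)+s\,\varphi(\nu(y))+s^3\varphi(\nu(z))=0$$
for all $s$. Hence $\varphi(\nu(y))=0$, and by density $\varphi$ vanishes on $\nu(L_\beta)$. In the same way it vanishes on $\nu(L_\gamma)$.

The map $\ad z_0\colon L_\alpha\to L_\beta$ is an isomorphism of $N$-modules. So there is $y_1\in R_\beta$ with $[n,y_1]=\varphi(n)y_0$, and the same argument shows that $\varphi$ vanishes on $\nu(L_\alpha)$. Thus the generators of $N$ commute with $x_1$, and $x_1\in U_\alpha=0$, a contradiction.

So the root spaces are one-dimensional. Then $L_0=0$ by Lemma \ref{gen}, and $N$ acts trivially on $L$, that is, $N=0$.
\end{proof}

\begin{proposition}\label{nondeg2}
If $r=2$ and the frame is nondegenerate, then $H=T$.
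\end{proposition}
\begin{proof}
Here $\dim L>3$, so every frame of $\g$ is nondegenerate by Proposition \ref{deg2}.

\underline{Step 1.} We extend $b$ to an invariant form on $L$. Let $x,x'$ lie in one root space and $y,y'$ in one root space. We claim that
\begin{equation}\label{sym}
b([[y,y'],x],x')=b([[x,x'],y],y').
\end{equation}
If the two roots are different, then by \eqref{inv} both sides are equal to
$$b([x,y],[x',y'])+b([x,y'],[x',y]).$$
If both roots are $\alpha$, we may assume that $y=[y_1,y_2]$ with $y_1\in L_\beta$, $y_2\in L_\gamma$. Then $[y,y']=[y_1,[y_2,y']]+[y_2,[y_1,y']]$. Put $k=[x,x']$. By the first case and \eqref{inv}, the left side of \eqref{sym} equals
$$b([k,y_1],[y_2,y'])+b([k,y_2],[y_1,y'])=b([k,y],y'),$$
as claimed.

By \eqref{sym} the formula $b(k,[x,x'])=b([k,x],x')$ defines a symmetric bilinear form on $L_0$. Declare different weight spaces to be orthogonal. The resulting form on $L$ is invariant. For triples containing a root vector this follows from \eqref{inv} and the definition. For $k,k'\in L_0$, both $b([k,k'],[x,x'])$ and $b(k,[k',[x,x']])$ equal $b([k,[k',x]],x')+b([k,x],[k',x'])$.

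\underline{Step 2.} Choose a nonzero $x\in L_\alpha$ commuting with $N$, and $x'\in L_\alpha$ with $b(x,x')=1$. Put $t=[x,x']$. Then $b(k,t)=\alpha(k)$ for all $k\in L_0$. For $y,y'$ in any root space $L_\epsilon$ we obtain
$$b([t,y],y')=\alpha([y,y'])=(\alpha,\epsilon)\,b(y,y').$$
So $t$ acts on all root spaces as $h_\alpha$ does, and $t=h_\alpha$. Consequently $T\subseteq L$, the form $b$ is nondegenerate on $T$, and $L_0=T\oplus(N\cap L)$ is an orthogonal decomposition. These statements hold for every two-dimensional torus of $\g$ with the same $b$, because any two invariant forms on $L$ are proportional.

\underline{Step 3.} Fix $e$ such that all $2^e$-th powers in $\g$ are semisimple. Call $a\in L$ \textit{regular} if $a^{2^e}$ and $a^{2^{e+1}}$ are linearly independent. The regular elements form an open subset of $L$, which is nonempty since $T\subseteq L$. For regular $a$ these two powers span a torus $T(a)\subseteq L$ commuting with $a$. By Step 2, $a_s$ is the orthogonal projection of $a$ onto $T(a)$. Thus $a_s$ is a rational function of $a$. Define $Q(a)$ and $P(a)$ by
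$$a_s^4=Q(a)a_s^2+P(a)a_s .$$
They are rational functions on $L$, and $\xi^3+Q(a)\xi+P(a)$ is the product of the factors $\xi+\epsilon(a)$ over the three roots $\epsilon$ of $T(a)$. This polynomial divides the characteristic polynomial of $\ad a$. By Gauss's lemma $Q$ is a polynomial function on $L$. It is homogeneous of degree 2, so it is a quadratic form. Let $B$ be its polar form.

The function $Q$ was built from the 2-map and the form $b$ by rational operations. For $y\in L$ both are preserved by the automorphism $1+\varepsilon\ad y$ over the dual numbers $K[\varepsilon]$. Hence $B(a,[y,a])=0$ for all $a$, and $B$ is an invariant form. On $T$ we have $Q=\alpha^2+\alpha\beta+\beta^2$, so $B\neq0$. Therefore $B$ is nondegenerate.

For $k\in L_0$ we have $Q(k)=Q(k_s)$, first for regular $k$ and then by density. So $B(N\cap L,L_0)=0$. By invariance $L_0$ is $B$-orthogonal to the root spaces. It follows that $N\cap L=0$ and $L_0=T$.

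The same is true for each torus $T(a)$. So every regular $a$ lies in $T(a)$, and $a^2\in L$. By density $L$ is closed under the 2-map. Thus $\g=L$ and $H=T$.
\end{proof}

We return to arbitrary $r$.

\begin{corollary}\label{comp}
Let $\alpha,\beta$ be real roots with $(\alpha,\beta)=1$, and let $x\in L_\alpha$, $y\in L_\beta$. Then
$$q([x,y])=q(x)q(y).$$
In particular, $\alpha+\beta$ is real. If the frame is nondegenerate, then $[x,[x,y]]=q(x)y$.
\end{corollary}
\begin{proof}
First let $r=2$. Then $H=T$, so $x^2=q(x)h_\alpha$ for all root vectors. For $z=[x,y]$ we get $[z,x]=q(x)y$ and $[z,y]=q(y)x$. Hence $q(z)y=[z,[z,y]]=q(x)q(y)y$.

In general, take $S$ and $\pi$ from Lemma \ref{quot}. By (T1), (T2) and \eqref{rigid}, the torus $Kh_\alpha+Kh_\beta$ has maximal dimension in the domain of $\pi$. Since $S$ has absolute toral rank 2, the kernel of $\pi$ is nil and $\pi$ is injective on this torus. So $\pi$ preserves root spaces and the function $q$, and the first formula follows from the case $r=2$. If $y\in L_\beta\cap\ker\pi$, then $[y,L_\beta]$ consists of nilpotent elements, so $y$ lies in the radical of $b$. For a nondegenerate frame $\pi$ is therefore injective on $L_\beta$, and the second formula also follows from the case $r=2$.
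\end{proof}

\section{The classification}

\begin{theorem}\label{kap}
If the frame is degenerate, then the set of roots is $\Delta$, the root spaces are one-dimensional, and $L\cong\mathcal K(\Delta)$.
\end{theorem}
\begin{proof}
Let $\alpha,\beta$ be distinct and nonzero, and put $\gamma=\alpha+\beta$. By \eqref{rigid} there are two cases.

(a) $\alpha(T_\beta)=\beta(T_\alpha)=0$. Choose $\delta$ with $(\delta,\alpha)=0$ and $(\delta,\gamma)=1$. It vanishes on $F_\alpha$ and on $L_0\subseteq N$. By Lemma \ref{key} it vanishes on $[L_\alpha,L_\beta]$, that is, $[L_\alpha,L_\beta]\subseteq R_\gamma$.

(b) $(\alpha,\beta)=1$, and at least one of $\alpha,\beta$ is real. If $\gamma$ is not real, then $R_\gamma=L_\gamma$. If $\gamma$ is real, then by Corollary \ref{comp} all three roots are real and $q([x,y])=q(x)q(y)$ for $x\in L_\alpha$, $y\in L_\beta$.

In both cases $[L_\beta,R_\alpha]\subseteq R_\gamma$. Since real roots exist, Lemma \ref{ideal} gives $R_\alpha=0$ for all $\alpha$. So every root is real and every root space is one-dimensional. Then $L_0=0$ by Lemma \ref{gen}, and the set of roots is $\Delta$ by \eqref{delta}.

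Choose $e_\alpha\in L_\alpha$ with $q(e_\alpha)=1$. If $(\alpha,\beta)=0$, then $[e_\alpha,e_\beta]=0$ by (a). If $(\alpha,\beta)=1$, then $q([e_\alpha,e_\beta])=1$, so $[e_\alpha,e_\beta]=e_{\alpha+\beta}$.
\end{proof}

\begin{theorem}\label{class}
If the frame is nondegenerate, then the set of roots is $\Delta$, $L_0=T$, and $L$ is classical.
\end{theorem}
\begin{proof}
The root spaces have dimension at least 2. By Theorem \ref{kap} all frames in $\X$ are nondegenerate. Every root is real because $b\neq0$ on its root space, so the set of roots is $\Delta$.

\underline{Step 1.} Let $x\in L_\alpha$. By Corollary \ref{comp} the derivation $x^2+q(x)h_\alpha$ kills all $L_\beta$ with $(\alpha,\beta)=1$. These spaces generate $L$ by Lemma \ref{gen}. Hence
$$x^2=q(x)h_\alpha,\qquad [x,x']=b(x,x')h_\alpha\qquad(x,x'\in L_\alpha).$$
It follows from \eqref{sum} that $H=T=L_0$. The function $q$ is a quadratic form on $L_\alpha$ with nondegenerate polar form $b$. So $L_\alpha$ is spanned by vectors $x$ with $x^2=0$.

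\underline{Step 2.} We show that
\begin{equation}\label{orth}
[L_\alpha,L_\beta]=0\quad\text{for distinct nonzero }\alpha,\beta\text{ with }(\alpha,\beta)=0.
\end{equation}
Put $\gamma=\alpha+\beta$. Let $x\in L_\alpha$ and $y\in L_\beta$ with $y^2=0$. Consider the frame $t_i'=t_i+\beta_iy$, which lies in $\X$ by Proposition \ref{switch}. The elements $h_\alpha,h_\beta,h_\gamma$ are the same for both frames. The vector $x'=x+[y,x]$ has weight $\alpha$ for the new frame, and
$$x'^2=q(x)h_\alpha+q([x,y])h_\gamma ,$$
because $[x,[x,y]]=q(x)[h_\alpha,y]=0$. By Step 1, $x'^2\in Kh_\alpha$. Therefore
\begin{equation}\label{sq}
[x,y]^2=0 .
\end{equation}
This holds for every frame in $\X$ and every orthogonal pair of distinct nonzero characters.

Now let $z\in L_\gamma$ with $z^2=0$, and put $c=b([x,y],z)$. The vector $z'=z+[y,z]$ has weight $\gamma$ for the new frame, and $z'^2=0$ by \eqref{sq}. We have
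$$[x,[y,z]]=ch_\alpha,\qquad [[y,x],z]=ch_\gamma,\qquad [[y,x],[y,z]]=c[y,h_\alpha]=0 .$$
Hence $[x',z']=[x,z]+ch_\beta$. Applying \eqref{sq} to $x,z$ and to $x',z'$, we get $0=[x',z']^2=c^2h_\beta$. So $c=0$. Since such $y$ and $z$ span $L_\beta$ and $L_\gamma$, and $b$ is nondegenerate, \eqref{orth} follows.

\underline{Step 3.} Let $x\in L_\alpha$ with $x^2=0$, and put $X=\ad x$. Let $f$ be the linear form on $L$ which equals $b(x,\cdot)$ on $L_\alpha$ and vanishes on the other weight spaces. We verify Premet's identity for an extremal element (cf. \cite{CI}):
\begin{equation}\label{prem}
[Xa,Xa']=f([a,a'])x+f(a)Xa'+f(a')Xa .
\end{equation}
Both sides are symmetric and bilinear, and the left side equals $X[a,Xa']$. Let $a\in L_\beta$ and $a'\in L_{\beta'}$.

If $\beta=0$, then $Xa=\alpha(a)x$ and both sides vanish. If $\beta=\beta'=\alpha$, both sides vanish again. If $\beta=\alpha$ and $\beta'\neq0,\alpha$, then $Xa=f(a)h_\alpha$, and both sides equal $f(a)Xa'$ by \eqref{orth}. It remains to consider $\beta,\beta'\notin\{0,\alpha\}$, when \eqref{prem} reads $[Xa,Xa']=f([a,a'])x$.
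\begin{itemize}
\item If $\beta'=\alpha+\beta$, the left side is $b(a,Xa')[x,h_\beta]=(\alpha,\beta)f([a,a'])x$. This equals the right side, since $[a,a']=0$ when $(\alpha,\beta)=0$.
\item If $\beta'=\beta$, the right side is zero, and the left side is $b(Xa,Xa')h_{\alpha+\beta}=b(a,X^2a')h_{\alpha+\beta}=0$.
\item Otherwise the right side is zero. By \eqref{orth} a nonzero left side would force $(\alpha,\beta')=(\beta,\alpha+\beta')=(\alpha+\beta,\alpha+\beta')=1$. This is impossible, because the third number is the sum of the first two.
\end{itemize}

It follows from \eqref{prem} and $X^2=0$ that the maps
$$a\mapsto a+sXa+s^2f(a)x\qquad(s\in K)$$
form a one-parameter group of automorphisms of $L$ with tangent vector $X$.

\underline{Step 4.} Let $G$ be the identity component of the algebraic group $\operatorname{Aut}L$. The vectors $x$ from Step 3 generate $L$. So $\ad L$ is contained in $\Lie G\subseteq\Der L$, and it is a $G$-stable ideal there. Every $G$-submodule of $L$ is therefore an ideal of $L$. Thus $L$ is a faithful irreducible $G$-module, and $G$ is reductive. Its centre acts by scalar automorphisms and is trivial, so $G$ is semisimple. The highest weight of $L\subseteq\Lie G$ is a root of one simple factor of $G$. The other factors act trivially on $L$, so $G$ is simple. Hence $L$ is classical.
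\end{proof}

We now drop the assumption made at the beginning of Section 3.

\begin{theorem}\label{main}
Let $L$ be a finite-dimensional simple Lie algebra over an algebraically closed field of characteristic $2$. Let $r$ be its absolute toral rank, and let $T$ be a torus of dimension $r$ in the restricted subalgebra of $\Der L$ generated by $L$. Then the toral stabilizer is transitive on the roots of $T$, all root spaces have the same dimension, and at least one of the following holds:
\begin{itemize}
\item[$i.$] $L$ is classical, and its roots form one of the sets {\rm(K1)--(K3)};
\item[$ii.$] $L$ is the Kaplansky algebra $\mathcal K(\Delta)$, where $\Delta$ is its set of roots;
\item[$iii.$] $r\geqslant3$, the toral stabilizer is $GL_r(\F_2)$, and all $2^r-1$ nonzero characters of $T$ are roots.
\end{itemize}
\end{theorem}
\begin{proof}
Choose a frame in $\X$ spanning $T$. By Theorems \ref{irr} and \ref{mcl}, either $r\geqslant3$ and $W=W_0=GL(\Gamma)$, or $W_0$ preserves a nondegenerate alternating form. In the first case $iii$ follows from \eqref{mult}. In the second case Theorems \ref{kap} and \ref{class} apply, and $W_0$ is transitive on the set of roots $\Delta$.
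\end{proof}

\begin{corollary}
Suppose that $L$ is neither classical nor a Kaplansky algebra. Then for every $a\in\g$ the eigenvalues of $\ad a$ on $L$, together with $0$, form an additive subgroup of $K$, and all nonzero eigenvalues have the same multiplicity.
\end{corollary}
\begin{proof}
Let $m$ be the common dimension of the root spaces, $l=\dim L_0$, and let $\chi_a$ be the characteristic polynomial of $\ad a$ on $L$. The elements $a\in\g$ for which $a_s$ generates a torus of dimension $r$ form a dense open set. For them $iii$ gives
$$\xi^m\chi_a(\xi)=\xi^lf(\xi)^m,\qquad f(\xi)=\prod_{\gamma\in\Gamma}(\xi+\gamma(a)),$$
and $f$ is a monic additive polynomial of degree $2^r$. The map $f\mapsto f^m$ on such polynomials is a finite morphism, so its image is closed. Hence an identity of this form, with some monic additive $f$, holds for every $a\in\g$. The roots of an additive polynomial form a group and have equal multiplicities.
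\end{proof}

\begin{corollary}
{\rm(1)} If $\dim L<2^r-1$, then $L$ is classical or a Kaplansky algebra.

{\rm(2)} If $\dim L\leqslant13$, then $L$ is isomorphic to $\mathfrak s$, to $\mathfrak{sl}_3$ or to the algebra of alternating $5\times5$ matrices, or else $\dim L=7$, $r=3$ and the root spaces are one-dimensional.
\end{corollary}
\begin{proof}
In case $iii$ we have $\dim L=(2^r-1)m+\dim L_0$ with $r\geqslant3$, which gives (1). If $m\geqslant2$, then $\dim L\geqslant14$. If $m=1$, then $L_0=0$ by Lemma \ref{gen}, and $\dim L=2^r-1$. The dimensions in cases $i$ and $ii$ were listed in Section 0.
\end{proof}

Seven-dimensional simple algebras are studied in \cite{GG}.

\begin{corollary}
Every non-solvable Lie algebra over $K$ has a subalgebra with quotient $\mathfrak s$. In particular, $\mathfrak s$ is the only simple Lie algebra all of whose proper subalgebras are solvable.
\end{corollary}
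\begin{proof}
It suffices to consider a simple algebra $L$. The transvections $\tau_{\alpha,\phi}$ with $0\neq\phi\in F_\alpha$ form a nonempty set stable under conjugation by $W$. By Theorem \ref{mcl} they are all the transvections of $W_0$, and so there are $\alpha,\beta$ with $\beta(F_\alpha)\neq0$ and $\alpha(F_\beta)\neq0$.

The condition $\beta(T_\alpha)\ne0$ means that $(\ad x)^2$ is not nilpotent on $L_\beta$ for some $x\in L_\alpha$. So it is an open condition on the frame. Since $\X$ is irreducible, some frame satisfies both $\beta(T_\alpha)\neq0$ and $\alpha(T_\beta)\neq0$. Lemma \ref{quot} gives a simple subquotient of absolute toral rank 2. By Section 4, two vectors $x,y$ in different root spaces of this subquotient with $q(x)=q(y)=1$ span, together with $[x,y]$, a copy of $\mathfrak s$.
\end{proof}

\textbf{Example.} Let $n\geqslant4$ and $\mathbf 1=(1,\ldots,1)\in\F_2^n$. Let $L$ have a basis $e_v$, $v\in\F_2^n\setminus\{0,\mathbf 1\}$, with $[e_v,e_w]=(v\cdot w)e_{v+w}$, where $e_0=e_{\mathbf 1}=0$. This simple algebra belongs to the non-alternating series of \cite{Kap}, which was generalized in \cite{Lin} and \cite{KKC}. The derivation $e_v^2$ is zero if $v$ has odd weight, and it multiplies $e_w$ by $v\cdot w$ if $v$ has even weight. These derivations span a self-centralizing torus $T$ of dimension $n-1$, and $\g=L\oplus T$. By semicontinuity the centralizer of $a_s$ has dimension at most $n-1$ for generic $a\in\g$, so $r=n-1$.

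The characters form the group $\F_2^n/\langle\mathbf 1\rangle$, every root space has dimension 2, and $L_0=0$. This is incompatible with both Theorem \ref{kap} and Theorem \ref{class}. Hence the toral stabilizer is $GL_{n-1}(\F_2)$. For odd $n$ the tori $T_\alpha$ attached to this particular $T$ are one-dimensional, and their transvections preserve a symplectic form. So it is essential that the groups $F_\alpha$ are defined by means of all frames in $\X$.

\end{document}
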